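\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\Q{\mathbf Q}\def\B{\mathbf B}\def\W{\mathbf W}
\def\D{\mathcal D}\def\cH{\mathcal H}\def\cN{\mathcal N}
\def\cP{\mathcal P}\def\cA{\mathcal A}\def\K{\mathcal K}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Relations and orbits of the braid group action\\ on categories of duplexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents
\vspace{0.2in}

\centerline{\textbf{Introduction}}
\medskip

Frenkel, Khovanov and Schiffmann \cite{FKS} described the points of Nakajima varieties as modules over the skew-zigzag algebra $A$ of a graph $\Q$, equipped with a differential whose square is a central element $c=(c_a)$. To each loopless vertex $a$ they attached a functor $\mathcal R_a$ which changes $c$ by the simple reflection $s_a$. They proved that these functors satisfy the braid relations, and that $\mathcal R_a^2\cong\mathrm{Id}$ when $c_a\ne0$, so that for generic $c$ the Weyl group acts. This leaves open whether further relations hold, and which complexes can be reached from the points of quiver varieties. We answer both questions for every graph and every $c$.

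\paragraph{}Most earlier work concerns $c=0$. There the action is faithful in type $A$ \cite{KS}, in types $ADE$ \cite{BT} and in affine type $A$ \cite{IUU}. Recently OpenAI proved the $K(\pi,1)$ conjecture for Artin groups \cite{O1}, and showed that for any graph the projective at a framing vertex has trivial stabilizer \cite{O2}. Spherical objects were classified in affine type $A$ by Ishii and Uehara \cite{IU}, and in Dynkin type in \cite{BDL,HW}. Hara and Wemyss \cite{HW} also treated Dynkin complexes without negative self-extensions. For arbitrary $c$, Crawley-Boevey and Kimura \cite{CK} established the braid relations for reflection functors on modules over deformed preprojective algebras.

\paragraph{}In Section 3 we determine the orbits. Every finitely generated projective complex $X$ with
$$\End(X)=\C,\qquad \Hom(X,X[k])=0\quad(k<0)$$
is carried by a braid and a shift to a solution of the complex moment map equation (Theorem \ref{T:orbits}). In particular, every spherical object is obtained from a projective module $P_a$, for wild graphs as well as tame ones.

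In Section 4 we show that the relations found in \cite{FKS} are complete: a braid acts trivially at the parameter $c$ if and only if it is a product of conjugates of squares $\mathcal R_a^2$, each taken where the $a$-th parameter is nonzero (Theorem \ref{T:relations}). For $c=0$ this is essentially the result of \cite{O2}, and for generic $c$ it follows from \cite{FKS}. We prove it uniformly for all $c$.

In Section 5 we deduce that, for any connected graph without loops, the space of stability conditions on the associated 2-Calabi--Yau category is connected (Theorem \ref{T:stab}). This was conjectured by Ikeda \cite{I}, and was known in Dynkin type and in affine type $A$ \cite{BDL,HW,IUU}. Outside Dynkin type, the other half of his conjecture, simple connectedness, also follows, and with \cite{O1} the space is contractible. For K3 surfaces, a related result on connected components appears in \cite{K3}.

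\paragraph{}Our method builds on \cite{O1,O2}. The harmonic height, its comparison with a polytope of submodules, and the lowering of paths of cosets come from those papers. Proposition \ref{P:descent} extends their obstruction to isolated null layers from the orbit of a framing object to all complexes as above, and to nonzero $c$. Lemma \ref{L:ext} goes back to \cite{IU}, Lemma \ref{L:tilt} for $c=0$ to \cite{BKT}, and Lemma \ref{L:free} adapts \cite{HW}. No result of \cite{O1,O2} is used, except for contractibility. Theorem \ref{T:orbits} concerns $\Z$-graded complexes, and we do not prove a 2-periodic version of it.

\section{Categories of $(A,c)$-complexes}

\paragraph{1.1.} Let $\Q=(I,E)$ be a finite graph, possibly with loops and multiple edges, and let $I^{re}$ be the set of loopless vertices. An oriented edge $h$ has a source $o(h)$, a target $i(h)$, a reverse $\bar h$ and a sign $\epsilon(h)=-\epsilon(\bar h)$. The algebra $A$ has a basis consisting of idempotents $(a)$, oriented edges $h$ and central elements $z_a$, of degrees $0$, $1$ and $2$. The only nonzero products of basis elements of positive degree are $h\bar h=\epsilon(h)z_{o(h)}$. Put $P_a=A(a)$, and let $S_a$ be its simple quotient.

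Give $\R^I$ the basis $\alpha_a$ and the form
$$(\alpha_a,\alpha_b)=2\delta_{ab}-\#\{h: o(h)=a,\ i(h)=b\}.$$
Inequalities between vectors are coordinatewise. A vector $v$ is \emph{antidominant} if $(v,\alpha_a)\le0$ for all $a$. If $v\ge0$, this inequality is automatic when $a$ carries a loop or $v_a=0$.

Let $\W$ be the Weyl group and $\B$ the braid group. The latter has generators $\sigma_a$, $a\in I^{re}$, which commute for vertices that are not joined and satisfy the braid relation for vertices joined by one edge. We write $\sigma_w$ for the positive lift of $w\in\W$. A parameter $c\in\C^I$ is viewed both as $\sum c_az_a\in A$ and as the linear form $\alpha_a\mapsto c_a$. The group $\B$ acts on parameters through $\W$.

\paragraph{1.2.} An $(A,c)$-complex is a $\Z$-graded $A$-module with a degree one map $d$ which supercommutes with $A$ and satisfies $d^2=c$. Its $\Z/2\Z$-graded analogue is a \emph{duplex}, and $\K_2(A,c)$ is the homotopy category of duplexes. Let $\D_c$ be the homotopy category of $(A,c)$-complexes that are finitely generated and projective over $A$. It is triangulated. We write $\Hom^k(X,Y)=\Hom(X,Y[k])$ and call $X,Y$ \emph{orthogonal} if all these spaces vanish. The trace $z_a\mapsto1$ is supersymmetric and nondegenerate, so the supertrace of a composition gives
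\begin{equation}\label{E:CY}
\Hom^k(X,Y)\cong\Hom^{2-k}(Y,X)^*.
\end{equation}

Write $X=\bigoplus P_a\otimes V_a$ with graded spaces $V_a$, and decompose $d=d_0+d_1+d_2$ by path length. After splitting off contractible summands we may assume that $X$ is \emph{minimal}, that is, $d_0=0$. Then $d_1$ preserves the degree on $V$ and $d_2$ lowers it by one. The subcomplexes generated by $V^{\le k}$ therefore define a bounded t-structure.

Its heart $\cH$ consists of the complexes with $V=V^0$. As in \cite[\S5.2]{FKS}, these are collections of maps $B_h:V_{o(h)}\to V_{i(h)}$ with
\begin{equation}\label{E:moment}
\sum_{o(h)=a}\epsilon(\bar h)B_{\bar h}B_h=c_a\,\mathrm{Id}.
\end{equation}
We call objects of $\cH$ \emph{modules}; they are the finite-dimensional modules over the deformed preprojective algebra. If $c_a=0$, then $P_a$ with zero differential is a simple module.

The cohomology objects $H^kX\in\cH$ are the \emph{layers} of $X$, and $\D^{[l,m]}$ consists of the objects with layers in degrees $l,\dots,m$. Let $[M]$ be the dimension vector of a module, and put $[X]=\sum(-1)^k[H^kX]$. The Euler form is $(X,Y)=([X],[Y])$. By (\ref{E:CY}), objects $M,N$ in the heart of any t-structure satisfy
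\begin{equation}\label{E:euler}
(M,N)=\dim\Hom(M,N)+\dim\Hom(N,M)-\dim\Ext^1(M,N).
\end{equation}

We call $X$ \emph{Schurian} if $\End(X)$ is semisimple and $\Hom^k(X,X)=0$ for $k<0$. We call it \emph{connected} if it is not the sum of two nonzero orthogonal objects.

\begin{lem}\label{L:ext}
If $\Ext^1(H^jX,H^kY)\ne0$, then $\Hom^{1+k-j}(X,Y)\ne0$. If $X$ is Schurian, then $\Ext^1(H^jX,H^kX)=0$ for $j\ne k$.
\end{lem}
\begin{proof}
Take $X,Y$ minimal and decompose the Hom complex by path length as $C_0\oplus C_1\oplus C_2$. Its differential is $D_1+D_2$, where $D_r$ raises path length by $r$, and $D_1$ computes the morphisms between layers. A $D_1$-cocycle in $C_1$ is a cocycle. If it is a coboundary, then it is a $D_1$-coboundary. This proves the first claim.

For $X=Y$ and $k<j$ the resulting morphism has degree at most $0$. In degree $0$ it belongs to the nilpotent ideal of maps without a $C_0$-component. So it vanishes if $X$ is Schurian. The case $k>j$ follows from (\ref{E:CY}).
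\end{proof}

\paragraph{1.3.} The functor $\mathcal R_a$ of \cite[\S6.2]{FKS} is the tensor product with
$$A\oplus\big(P_a\otimes(a)A\big)[1].$$
The differential has components $-c_am_a$ and $\Delta_a$, where $m_a$ is the multiplication and
$$\Delta_a(1)=z_a\otimes(a)+(a)\otimes z_a+\sum_{o(h)=a}\epsilon(h)\,\bar h\otimes h.$$
The inverse functor is given by the same bimodule with the scalar moved from $m_a$ to $\Delta_a$. By \cite[Propositions 6.1--6.3, Theorem 2]{FKS}, the functors $\mathcal R_a:\K_2(A,c)\to\K_2(A,s_ac)$ are equivalences satisfying the braid relations, and $\mathcal R_a^2\cong\mathrm{Id}$ if $c_a\ne0$. With the shift displayed above, the bimodule maps in those proofs are homogeneous. The same statements thus hold for the categories $\D_c$. We write $\beta X$ for the action of $\beta\in\B$, where $\sigma_a$ acts by $\mathcal R_a$.

\begin{lem}\label{L:simple}
Let $a\in I^{re}$, $X\in\D_c$ and $M\in\cH$.
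\begin{enumerate}
\item[i)] We have $[\sigma_a^{\pm1}X]=s_a[X]$, and $[H^k(\sigma_a^{\pm1}X)]$ agrees with $[H^kX]$ away from $a$.
\item[ii)] The object $\sigma_aM$ lies in $\D^{[-1,0]}$. It fails to be a module exactly when $c_a=0$ and $P_a\subset M$. The object $\sigma_a^{-1}M$ lies in $\D^{[0,1]}$. It fails to be a module exactly when $c_a=0$ and $P_a$ is a quotient of $M$.
\item[iii)] If $c_a=0$ and $X$ is orthogonal to $P_a$, then $\sigma_a^{\pm1}X\cong X$.
\end{enumerate}
\end{lem}
\begin{proof}
The dimensions of the layers are those of the cohomology of the reduction modulo the radical of $A$. Both functors add only copies of $P_a$. For $M$, put $U=\bigoplus_{o(h)=a}V_{i(h)}$, so that $(a)M=V_a\oplus U\oplus V_a$. Cancel the isomorphism induced by $\Delta_a$. The $a$-component of the reduction of $\sigma_aM$ becomes $V_a\to U$, in degrees $-1,0$. For $\sigma_a^{-1}M$, cancelling $m_a$ leaves $U\to V_a$, in degrees $0,1$. The composite of these two maps is $\pm c_a$ by (\ref{E:moment}). This gives i) and ii). In iii) the added complex $P_a\otimes(a)X[1]$ is contractible.
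\end{proof}

These properties are preserved if we pass to opposite categories, reverse degrees and replace each $\sigma_a$ by $\sigma_a^{-1}$. The statements proved from them below therefore have \emph{duals}.

\section{Subgraphs of finite type}

\paragraph{2.1.} A subset $T\subset I^{re}$ is of \emph{finite type} if the subgroup $\W_T$ is finite. Let $p_T(v)$ be the average of the $\W_T$-orbit of $v$. It is the unique vector which agrees with $v$ outside $T$ and is orthogonal to $\R^T$. The inverse Cartan matrix of $T$ has nonnegative entries, so $p_T(v)$ is an increasing linear function of the coordinates of $v$ outside $T$. By Lemma \ref{L:simple}, $p_T([H^mX])$ is constant on $\B_T$-orbits.

\begin{lem}\label{L:harm}
Let $p=p_T(p)\ge0$.
\begin{enumerate}
\item[i)] If $D\subset I^{re}$ is nonempty and $(p,\alpha_a)>0$ on $D$, then $T\cup D$ is of finite type, $p_{T\cup D}(p)\le p$ and $p_{T\cup D}(p)\ne p$.
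\item[ii)] If $T'$ is of finite type and $(p,\alpha_a)\le0$ on $T'$, then $p_{T'}(p)\ge p$.
\end{enumerate}
\end{lem}
\begin{proof}
Restrict $p$ to a component of $T\cup D$ which meets $D$. We get a nonnegative vector whose image under the Cartan matrix is nonnegative and nonzero. This forces finite type \cite[Theorem 4.3]{K}. The inequalities follow from $p_{T'}(p)=p-\sum_{a\in T'}(p,\alpha_a)\omega_a$, where the $\omega_a\ge0$ are the fundamental weights of $T'$.
\end{proof}

\paragraph{2.2.} Fix $T$ of finite type. A \emph{$T$-module} is a module supported on $T$. A module is \emph{$T$-free} if it contains no nonzero $T$-module.

\begin{lem}\label{L:tilt}
For $w\in\W_T$ and $M\in\cH$, there is a $T$-submodule $N_w\subset M$ with $\sigma_wN_w\in\cH[1]$ and $\sigma_w(M/N_w)\in\cH$. For every $T$-submodule $N\subset M$,
$$w[M/N]\le w[M/N_w]=[H^0(\sigma_wM)].$$
\end{lem}
\begin{proof}
Suppose that $\sigma_w\cH\subset\D^{[-1,0]}$. Then the hearts $\cH$ and $\sigma_w^{-1}\cH$ are related by a tilt, and the torsion part of $M$ is the required $N_w$. It is supported on $T$ by Lemma \ref{L:simple} i).

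We prove the inclusion by induction on length. Let $s_aw>w$. If $\sigma_a\sigma_wM$ had a layer in degree $-2$, then $P_a$ would embed in $H^{-1}(\sigma_wM)=\sigma_wN_w[-1]$. This gives $\sigma_w^{-1}P_a\in\cH[-1]$, which contradicts $w^{-1}\alpha_a>0$.

Finally, $H^0(\sigma_w(M/N))$ is a quotient of $H^0(\sigma_wM)$, and its dimension vector is at least $w[M/N]$.
\end{proof}

Let $X\in\D^{[l,m]}$ have top layer $M=H^mX$, and put $p=p_T([M])$. For a linear form $\theta$ on $\R^T$ define
$$f(\theta)=\max_N\theta([M/N]-p),$$
where $N$ runs over the $T$-submodules of $M$. The forms $\theta_{t,w}:v\mapsto(wv)_t$, $t\in T$, span the Weyl chamber indexed by $w$. By Lemma \ref{L:tilt}, the convex function $f$ is linear on each chamber, and
\begin{equation}\label{E:f}
f(\theta_{t,w})=[H^m(\sigma_wX)]_t-p_t.
\end{equation}
If $H^lX$ is $T$-free, then $\sigma_wX\in\D^{[l,m]}$ for every $w\in\W_T$.

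\paragraph{2.3.} Order $\C=\R^2$ lexicographically. We say that $c$ is \emph{normal} on $T$ if $c_a\ge0$ for all $a\in T$, and then put $T_0=\{a\in T:c_a=0\}$. Any parameter becomes normal after finitely many reflections at vertices of $T$ with $c_a<0$. The corresponding functors preserve $\cH$.

Let $c$ be normal. Traces in (\ref{E:moment}) show that a $T$-module is supported on $T_0$. Preprojective algebras of Dynkin type are finite-dimensional, so such a module is an iterated extension of the $P_a$, $a\in T_0$.

\begin{lem}\label{L:free}
Let $c$ be normal on $T$, let $X\in\D^{[l,m]}$ be Schurian, and let $l\le k<m$. Suppose that the layers of $X$ below degree $k$ are orthogonal to all $P_a$, $a\in T_0$. Then for some $w\in\W_{T_0}$, the object $X'=\sigma_w^{-1}X$ lies in $\D^{[l,m]}$, has the same layers as $X$ below degree $k$, and has $T$-free $k$-th layer.

The same holds for $l=k=m$ if $\End(X)=\C$ and $X$ is not supported on $T$.
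\end{lem}
\begin{proof}
By Lemma \ref{L:simple}, every $\sigma_w^{-1}$ with $w\in\W_{T_0}$ fixes the layers below $k$ and keeps $\tau_{\ge k}X$ in $\D^{\ge k}$. Choose $w$ of maximal length with $X'\in\D^{\le m}$.

Suppose that $P_a\subset H^kX'$ with $a\in T_0$. Then $\sigma_a\tau_{\ge k}X'\notin\D^{\ge k}$, so $ws_a>w$. By maximality, $P_a$ is a quotient of $H^mX'$. The map $P_a[-k]\to\tau_{\ge k}X'$ lifts to $X'$ by orthogonality. The composite
$$X'\to P_a[-m]\to X'[k-m]$$
induces a nonzero map $H^mX'\to H^kX'$ with image $P_a$. In both cases this contradicts the hypotheses.
\end{proof}

\section{Orbits of the braid group}

\paragraph{3.1.} The following proposition is used in all three theorems.

\begin{prop}\label{P:descent}
Let $X\in\D^{[l,m]}$ be Schurian, with $l<m$. Let $T$ be of finite type, and suppose that $p=p_T([H^mX])$ is antidominant. Then there is $\gamma\in\B_T$ with $\gamma X\in\D^{[l,m]}$ such that either
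\begin{enumerate}
\item[a)] $[H^m(\gamma X)]_t<p_t$ for some $t\in T$, or
\item[b)] $H^m(\gamma X)$ is orthogonal to all other layers of $\gamma X$.
\end{enumerate}
\end{prop}
\begin{proof}
Call $\gamma\in\B_T$ allowed if $\gamma X\in\D^{[l,m]}$. We use induction on $|T|$. If $[H^m(\gamma X)]_t=p_t$ for an allowed $\gamma$ and some $t\in T$, apply the induction hypothesis to $\gamma X$ and $T\setminus\{t\}$, which give the same vector $p$. We may thus assume that
\begin{equation}\label{E:strict}
[H^m(\gamma X)]_t>p_t\qquad\text{for all allowed $\gamma$ and all $t\in T$}.
\end{equation}

Make $c$ normal on $T$. Let $k\le m$ be maximal such that, for some allowed $\gamma\in\B_{T_0}$, the layers of $\gamma X$ below $k$ are orthogonal to all $P_a$, $a\in T_0$. Replace $X$ by $\gamma X$. If $k<m$, we may also assume that $H^kX$ is $T$-free, by Lemma \ref{L:free}. By maximality, this layer is then not orthogonal to all the $P_a$.

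In either case the layers $H^jX$ with $j\le\min(k,m-1)$ are $T$-free. They include $H^lX$, so every $\sigma_w$, $w\in\W_T$, is allowed. Put $M=H^mX$. By (\ref{E:f}) and (\ref{E:strict}), $f(\theta)>0$ for all $\theta\ne0$. Hence $p$ is an interior point, in $p+\R^T$, of the convex hull of the vectors $[M/N]$, where $N$ runs over the $T$-submodules of $M$.

Let $G=H^jX$ with $j\le\min(k,m-1)$. We have $\Hom(N,G)=0$, and $\Ext^1(M,G)=0$ by Lemma \ref{L:ext}. Therefore $\Ext^1(M/N,G)=0$, and
$$(M/N,G)=\dim\Hom(M/N,G)+\dim\Hom(G,M/N)\ge0.$$
On the other hand $(p,[G])\le0$, since $p$ is antidominant. As $p$ is an interior point, all the numbers $(M/N,G)$ vanish. So $G$ is orthogonal to every $M/N$, including $M$. It is then orthogonal to every $N$, and to all composition factors of the $N$.

The vectors $[N]$ span $\R^T$, so these factors include all $P_a$, $a\in T_0$. If $k<m$, this is a contradiction for $G=H^kX$. Hence $k=m$, and b) holds.
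\end{proof}

\begin{prop}\label{P:shorten}
Let $J\subset I^{re}$, and let $X\in\D^{[l,m]}$ be Schurian and connected, with $l<m$. Suppose that the support of $H^mX$ does not meet $I^{re}\setminus J$. Then for some $\beta\in\B_J$, the object $\beta X$ lies in $\D^{[l,m-1]}$ or in $\cH[-m]$.
\end{prop}
\begin{proof}
Choose $\beta\in\B_J$ with $\beta X\in\D^{[l,m]}$, and $T\subset J$ of finite type, so as to minimize the sum of the coordinates of $p=p_T([H^m(\beta X)])$. This is possible because these vectors are nonnegative and have bounded denominators. By Lemma \ref{L:harm}, $(p,\alpha_a)\le0$ for $a\in J$. By the support condition, $p$ is antidominant.

Apply Proposition \ref{P:descent} to $\beta X$. In case a), the subset $T\setminus\{t\}$ would give a smaller vector. In case b), $\gamma\beta X$ is the orthogonal sum of its top layer and its lower truncation, and one of the two must vanish.
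\end{proof}

\paragraph{3.2.} We can now describe the orbits.

\begin{theorem}\label{T:orbits}
Let $\Q$ and $c$ be arbitrary, and let $X\in\D_c$ be Schurian and connected. Then $\beta X[k]$ is a module for some $\beta\in\B$ and $k\in\Z$. If $\End(X)=\C$, this module can be chosen to be some $P_a$, $a\in I^{re}$, or to have antidominant dimension vector. In particular, every spherical object of $\D_c$ is carried to some $P_a$ by a braid and a shift.
\end{theorem}
\begin{proof}
The first claim follows by iterating Proposition \ref{P:shorten} with $J=I^{re}$. Let $M$ be a module with $\End(M)=\C$, and suppose that $(M,\alpha_a)>0$ and $M\not\cong P_a$. Then $P_a$ is not both a submodule and a quotient of $M$. So one of $\sigma_a^{\pm1}M$ is a module, and its dimension is smaller. This proves the second claim. Finally, a spherical object has $(X,X)=2$, whereas an antidominant module has $(M,M)\le0$.
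\end{proof}

\noindent\textbf{Remark.} Join a new vertex $\infty$ to each $a$ by $w_a$ edges, and let $X$ be a complex on the enlarged graph containing $P_\infty$ once, in degree $0$. When $X$ is a module, it is a solution $(B,i,j)$ of Nakajima's complex moment map equation with framing $(w_a)$. Proposition \ref{P:shorten} and its dual need no reflection at $\infty$. So $X$ lies in the $\B$-orbit of a solution with trivial stabilizer if and only if it is Schurian with $\End(X)=\C$.

\section{Relations between the reflection functors}

\paragraph{4.1.} Let $\mathbf N_c\subset\B$ be generated by the elements $\beta^{-1}\sigma_a^2\beta$ with $(\beta c)_a\ne0$. We view $\Omega=\B/\mathbf N_c$ as a graph, in which $\beta$ is adjacent to the $\sigma_a^{\pm1}\beta$. Let $J$ denote the set of loopless vertices of $\Q$.

Enlarge $\Q$ by a vertex $\infty$, joined by one edge to each old vertex. Put $c_\infty=0$ and $F=P_\infty$. The object $\beta F$ depends only on the class of $\beta$ in $\Omega$, and it is Schurian with endomorphism ring $\C$. Its zeroth layer contains $\infty$ once, and its other layers are supported on $J$. For $l\le0\le m$, put
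$$\Omega[l,m]=\{\beta\in\Omega:\beta F\in\D^{[l,m]}\}.$$

\begin{lem}\label{L:orbit}
Let $T\subset J$ be of finite type, let $\beta_0\in\Omega$ be such that $\beta_0c$ is normal on $T$, and put $X=\beta_0F$.
\begin{enumerate}
\item[i)] Every element of $\B_T\beta_0$ has the form $\sigma_v\gamma\beta_0$, with $\gamma\in\B_{T_0}$ and $v\in\W_T$ minimal in $v\W_{T_0}$. Here $\sigma_v$ is a composite of reflections at vertices with nonzero parameter.
\item[ii)] Let $U=\{\gamma\in\B_{T_0}:\gamma X\in\D^{\le m}\}$. From any two elements of $U$ one can reach a common element by steps $\gamma\mapsto\sigma_a^{-1}\gamma$, $a\in T_0$, within $U$.
\end{enumerate}
\end{lem}
\begin{proof}
i) The roots of $T$ on which $\beta_0c$ vanishes are those of $T_0$, and a minimal $v$ inverts none of them. Let $a\in T$. If $s_av$ is minimal too, the relevant parameter is nonzero, so $\sigma_a^{\pm1}\sigma_v\gamma\beta_0=\sigma_{s_av}\gamma\beta_0$ in $\Omega$. Otherwise $s_av=vs_b$ with $b\in T_0$, and $\sigma_a\sigma_v=\sigma_v\sigma_b$.

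ii) We use that positive braid monoids of finite type are cancellative and have least common multiples \cite{BS}. The set $U$ is stable under left multiplication by positive braids. For $\gamma_1,\gamma_2\in U$, write $q_1\gamma_1=q_2\gamma_2=\gamma_0$ with $q_1,q_2$ positive. Choose a positive $r$ having both as left divisors. Consider the finite set of left divisors $q$ of $r$ with $q^{-1}\gamma_0\in U$. It is closed under taking left divisors.

Suppose that it contains $q\sigma_a$ and $q\sigma_b$. Then $H^m(q^{-1}\gamma_0X)$ has no nonzero quotient supported on $\{a,b\}$. By the dual of Lemma \ref{L:tilt}, the set contains $q\sigma_w$, where $w$ is the longest element of $\W_{\{a,b\}}$. By the diamond lemma it has a unique maximal element, and this can be reached from both $q_1$ and $q_2$.
\end{proof}

\paragraph{4.2.} Fix $l\le0\le m$. A \emph{cell} of type $T$, where $T\subset J$ is of finite type, is a $\B_T$-orbit $C\subset\Omega$ which meets $\Omega[l,m]$. A cell $C'\subset C$ of type $T'\subset T$ is a \emph{face} of $C$. It is a \emph{facet} if $|T\setminus T'|=1$. A \emph{chain} is a sequence of cells in which, of any two consecutive terms, one is a face of the other.

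The \emph{height} of $C$ is $p(C)=p_T([H^m(\beta F)])$, for any $\beta\in C$. We compare heights first by the sum of their coordinates and then lexicographically. This is a well-ordering. The facet of type $T\setminus\{t\}$ through $\beta$ is lower than $C$ exactly when $[H^m(\beta F)]_t<p(C)_t$. By the monotonicity of $p_T$, every lower face lies in a lower facet. Likewise, two lower facets through one element of $\Omega[l,m]$ have a common lower face.

\begin{prop}\label{P:link}
Any two lower faces of a cell $C$ are joined by a chain of lower faces of $C$.
\end{prop}
\begin{proof}
Choose $\beta_0\in C$ and $X$ as in Lemma \ref{L:orbit}. Call $\gamma\in\B_{T_0}$ a \emph{summit} if $\gamma X\in\D^{[l,m]}$ and $H^l(\gamma X)$ is $T$-free. Its \emph{apartment} is the set of all $\sigma_w\gamma\beta_0$, $w\in\W_T$. This set lies in $\Omega[l,m]$. By Lemmas \ref{L:free} and \ref{L:orbit} i), the apartments cover $C\cap\Omega[l,m]$.

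First fix a summit $\gamma$, and let $f$ be the function attached to $\gamma X$ in 2.2. The ray of $\theta_{t,w}$ depends only on $t$ and the coset $\W_{T\setminus\{t\}}w$. So does the facet of type $T\setminus\{t\}$ through $\sigma_w\gamma\beta_0$. By (\ref{E:f}), this facet is lower exactly when $f$ is negative on the ray. The set $\{f<0\}$ is convex, and every cone of the Weyl fan which meets it has a negative ray. Following a segment, we can therefore join two negative rays by a sequence of negative rays, with consecutive ones in a common chamber. So the lower facets in one apartment are joined by chains of lower faces.

Next let $\gamma'=\sigma_a^{-1}\gamma$, with $a\in T_0$ and $\gamma'X\in\D^{\le m}$. Then $\gamma'$ is a summit. Indeed, a nonzero map from a $T$-module $N$ to $H^l(\gamma'X)$ would give a nonzero map $H^0(\sigma_aN)\to H^l(\gamma X)$. We claim that if the apartment of $\gamma$ has a lower facet, then it shares one with the apartment of $\gamma'$.

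If $w\alpha_a>0$, then $\sigma_w\gamma=\sigma_{ws_a}\gamma'$. The chambers of these $w$ fill the half-space $\theta(\alpha_a)\ge0$. So it suffices to prove that
$$f(\theta\circ s_a)\le f(\theta)\qquad\text{when }\theta(\alpha_a)<0.$$
Let $L$ be the quotient of $H^m(\gamma X)$ by a $T$-submodule, and put $n=(L,\alpha_a)$. The module $L$ has no quotient $P_a$, so $n\le\dim\Hom(P_a,L)$ by (\ref{E:euler}). If $n\ge0$, then $s_a[L]=[L]-n\alpha_a$ is the class of another such quotient. If $n<0$, then $\theta(s_a[L]-p(C))<\theta([L]-p(C))$. This proves the claim, and Lemma \ref{L:orbit} ii) completes the proof.
\end{proof}

\begin{prop}\label{P:path}
Suppose that $\beta F\cong F$ and that $\beta$ is joined to $1$ by a path in $\Omega[l,m]$. If $m>0$, it is joined to $1$ in $\Omega[l,m-1]$. If $l=m=0$, then $\beta=1$ in $\Omega$.
\end{prop}
\begin{proof}
The path gives a chain from $\{1\}$ to $\{\beta\}$. Both ends have the least possible height $p_0$, which is $0$ if $m>0$ and $\alpha_\infty$ if $m=0$. Suppose that the greatest height $p$ in the chain is not $p_0$. Let $C_1,\dots,C_r$ be a maximal run of cells of height $p$, with lower neighbours $C_0$ and $C_{r+1}$. We will join these neighbours by a chain of cells lower than $p$. Put $D=\{a\in J:(p,\alpha_a)>0\}$.

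Suppose that $D\ne\emptyset$. Adding $D$ to the type of $C_i$ gives a lower cell $C_i^+$, by Lemma \ref{L:harm}, and these cells form a chain. If $C_0$ is a face of $C_1$, it is a face of $C_1^+$. Otherwise its type contains some $a\in D$, by Lemma \ref{L:harm} ii). Adding $a$ to the type of $C_1$ then gives a lower common face of $C_0$ and $C_1^+$. The other end is treated in the same way.

Suppose that $D=\emptyset$. Then $C_0$ is a face of $C_1$, and $C_{r+1}$ is a face of $C_r$. By Proposition \ref{P:link}, it is enough to find a lower face in each $C_i$. Let $T$ be the type of $C_i$.

If $m>0$, then $p$ is supported on $J$, so it is antidominant and Proposition \ref{P:descent} applies. In case b) the top layer is a direct summand, hence zero, and $p=0$. So a) holds and gives a lower facet.

If $l=m=0$, note that $(w\alpha_\infty,\alpha_a)$ is minus the height of the root $w^{-1}\alpha_a$. It never vanishes, and it is negative for all $a\in J$ only when $w=1$. As $p\ne\alpha_\infty$, it follows that $T\ne\emptyset$. The dimension vectors in an apartment of $C_i$ form a nontrivial $\W_T$-orbit with average $p$. One of them has a coordinate smaller than that of $p$, and this gives a lower facet.

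By well-ordering we arrive at a chain of cells of height $p_0$. If $m=0$, such cells have empty type, so $\beta=1$. If $m>0$, each of them meets $\Omega[l,m-1]$, by case b) of Proposition \ref{P:descent}. The intersection is connected by Lemma \ref{L:orbit}, because the functors $\sigma_a^{-1}$ preserve $\D^{\ge l}$. This gives the required path.
\end{proof}

\paragraph{4.3.} We return to the original algebra $A$. The module $S=\bigoplus_aS_a[-1]$ with zero differential is a duplex for every parameter. It represents the Nakajima variety with $\mathbf v=0$ and $\mathbf w=(1,\dots,1)$.

\begin{theorem}\label{T:relations}
Let $\Q$ and $c$ be arbitrary. For $\beta\in\B$ the following are equivalent:
\begin{enumerate}
\item[i)] $\beta\in\mathbf N_c$;
\item[ii)] $\beta c=c$, and $\beta$ acts on $\K_2(A,c)$ by a functor isomorphic to the identity;
\item[iii)] $\beta S\cong S$ in $\K_2(A,\beta c)$.
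\end{enumerate}
\end{theorem}
\begin{proof}
By 1.3, i) implies ii), and clearly ii) implies iii). Assume iii). Let $e$ be the sum of the idempotents of the old vertices in the enlarged algebra. The functor $X\mapsto eX$ commutes with the $\mathcal R_a$, $a\in J$. It sends $P_a$ to $P_a$ and $F$ to $S$.

Let $X$ be a minimal model of $\beta F$. The duplex $eX$ is homotopy equivalent to $S$, and its underlying module is $S\oplus\bigoplus P_a\otimes V_a$. Its differential lies in the radical of the category of $A$-modules. A homotopy equivalence between duplexes with radical differentials is an isomorphism. Hence $V=0$ and $\beta F\cong F$.

Any path from $1$ to $\beta$ lies in some $\Omega[l,m]$. Proposition \ref{P:path} and its dual replace it by a path in $\Omega[0,0]$, and then show that $\beta=1$ in $\Omega$.
\end{proof}

The theorem also holds for the stable categories of \cite[Theorem 1]{FKS}. Indeed, the relations hold there, and these categories map to the homotopy categories.

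\begin{corollary}\label{C:faithful}
Let $c=0$ and let $\Q$ have no loops. If $\beta P_a\cong P_a$ in $\D_0$ for all $a$, then $\beta=1$.
\end{corollary}
\begin{proof}
On the enlarged graph, $X=\beta F$ has nilpotent layers. For $a\ne\infty$ and $k\le0$ it satisfies $\Hom^k(P_a,X)=\Hom^k(X,P_a)=0$. Considering its extreme layers, we see that $X$ is a module whose socle and top involve only $F$. Since $F$ occurs once in $X$, we get $X\cong F$. Thus $\beta\in\mathbf N_0=\{1\}$.
\end{proof}

\section{Stability conditions}

\paragraph{5.1.} Let $\Q$ be connected and without loops, and let $c=0$. Let $\cN\subset\D_0$ be the triangulated subcategory generated by the $P_a$. From now on $\cH$ denotes its heart, the category of nilpotent modules. Outside Dynkin type, Koszul duality identifies $\cN$ with the bounded derived category of nilpotent modules over the preprojective algebra, and the $\mathcal R_a$ with inverse spherical twists. Since $\Q$ is connected, $\cN$ is not an orthogonal sum of two nonzero subcategories.

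\begin{corollary}\label{C:hearts}
Every heart of finite length of a bounded t-structure on $\cN$ is $\beta\cH[k]$ for some $\beta\in\B$ and $k\in\Z$.
\end{corollary}
\begin{proof}
The heart has $|I|$ simple objects, and their sum is Schurian and connected. By Theorem \ref{T:orbits} the heart is contained in some $\beta\cH[k]$. Nested hearts are equal.
\end{proof}

Let $\Stab(\cN)$ be the space of stability conditions $(Z,\cP)$ \cite{Br} with the support property: for some $C$, all semistable $Y$ satisfy $\|[Y]\|\le C|Z(Y)|$. We use the following standard facts \cite{Br,Ba}.
\begin{itemize}
\item The map to $Z$ is a local homeomorphism, and a path of central charges lifts as long as $C$ stays bounded.
\item If $\im Z$ is constant along the path, so is the heart $\cP(0,1]$.
\item Stability of an object is an open condition.
\item If $Y\in\cP(\phi)$, its stability after a sufficiently small deformation can be tested on its subobjects in $\cP(\phi)$.
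\end{itemize}
The \emph{principal component} contains the stability conditions with heart $\cH$. It is preserved by $\B$ and by shifts.

Theorem \ref{T:orbits} applies to stable objects. The class of a stable object is thus, up to sign, a real root or a $\W$-translate of an antidominant vector $g\ge0$. In the second case we call the object \emph{imaginary}. Recall that $wg\ge g$ for all $w\in\W$. In both cases the nonzero coordinates of the class have the same sign.

\paragraph{5.2.} Assume that $\Q$ is neither Dynkin nor affine. Let $\mathcal U$ be the union of the translates of one component of $\Stab(\cN)$ under $\B$ and shifts. We call a stability condition \emph{rational} if $Z$ takes values in $\mathbb Q+i\mathbb Q$.

\begin{lem}\label{L:imag}
Some rational point of $\mathcal U$ has an imaginary stable object.
\end{lem}
\begin{proof}
By openness it suffices to treat a generic point, where nonproportional classes have $\R$-independent charges. Take an integral $\delta\ne0$ with $(\delta,\delta)\le0$. Write $\delta=\sum[X_i]$ with $X_i$ stable and $\sum|Z(X_i)|$ minimal. The support property ensures that a minimum exists.

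Suppose that no $X_i$ is imaginary. Then $(X_i,X_j)<0$ for some pair. These two classes are not opposite, by minimality, so they are not proportional. After even shifts and relabelling, their phases satisfy $0<\phi_i-\phi_j<1$. By (\ref{E:euler}) there is a nonsplit extension $0\to X_j\to Y\to X_i\to0$.

The Harder--Narasimhan polygon of $Y$ lies in that of $X_i\oplus X_j$. It is different, because a subobject of charge $Z(X_i)$ would split the extension. Replacing $X_i,X_j$ by the stable factors of $Y$ therefore decreases the sum, a contradiction.
\end{proof}

\begin{lem}\label{L:regular}
Some point of $\mathcal U$ has a stable object $G\in\cH$ with $(G,\alpha_a)<0$ for all $a$.
\end{lem}
\begin{proof}
Consider rational points of $\mathcal U$ having a stable object $G\in\cH$ of antidominant class $g$. They exist by Lemma \ref{L:imag} and Theorem \ref{T:orbits}. Choose one for which $K=\{a:(g,\alpha_a)=0\}$ has the fewest elements, and rescale $Z$ so that $G$ has phase $1$ and charge $-1$. Put $U=\R^K$ and $\cA=\cP(0,1]$.

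Call $L\ne0$ \emph{elementary} if either it is simple in $\cP(1)$, or it lies in $\cP(0,1)$ and all its proper quotients in $\cA$ lie in $\cP(1)$. Elementary objects are stable. Since $\im Z$ is discrete, every object of $\cA$ has a finite filtration with elementary factors.

We claim that the class of an elementary $L$ lies in $U$ or in $U^\perp$. If $(L,G)=0$, it lies in $U$, because its coordinates have one sign. If it is proportional to $g$, it lies in $U^\perp$. In the remaining cases, choose $\ell=\pm[L]$ with $(\ell,g)<0$. We show that for every $n\ge0$, the vector $ng+\ell$ is up to sign the class of a stable object at a rational point of $\mathcal U$.

If $(L,G)>0$, then $L\in\cP(0,1)$, and by (\ref{E:euler}) it maps onto $G$. The kernel is elementary. It again pairs positively with $G$, since $(g,g)\le0$, so we can repeat.

If $(L,G)<0$, put $L_0=L$. By (\ref{E:euler}) there are nonsplit extensions $0\to L_n\to L_{n+1}\to G\to0$ for all $n$. Every nonzero subobject of $L_n$ meets $L$. For $L\in\cP(0,1)$, this shows that $L_n$ is elementary. For $L\in\cP(1)$, it shows that $L_n$ becomes stable after a small rational deformation which puts the phase of $L$ below that of $G$.

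For large $n$ these objects are imaginary, and the $\W$-orbit of $ng+\ell$ is nonnegative. Minimizing the sum of coordinates, we find $w\in\W_K$ with $(w\ell,\alpha_a)\le0$ for all $a\in K$. Since $wg=g$, the vector $w(ng+\ell)=ng+w\ell$ is antidominant for all large $n$, and it pairs negatively with $\alpha_a$ for $a\notin K$. By the choice of $K$, it is orthogonal to $U$. Hence $\ell\in U^\perp$, which proves the claim.

It follows that $U+U^\perp=\R^I$, so $U\cap U^\perp$ lies in the radical of the form. As $\Q$ is not affine, this radical contains no nonzero nonnegative vector. Each elementary object therefore has exactly one \emph{kind}, $U$ or $U^\perp$. In a short exact sequence of three elementary objects, two are of the same kind, and hence all three are.

A nonzero map between elementary objects is an isomorphism, a surjection onto a simple object of $\cP(1)$ with elementary kernel, or an injection with cokernel in $\cP(1)$. In the last case all intermediate subobjects are elementary. So there are no nonzero maps between objects of different kinds. By (\ref{E:euler}), such objects are orthogonal.

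Since $\cN$ is not an orthogonal sum, only one kind occurs. It is $U^\perp$, the kind of $G$. Thus $U^\perp=\R^I$ and $K=\emptyset$.
\end{proof}

\paragraph{5.3.} We obtain the following.

\begin{theorem}\label{T:stab}
For every connected graph without loops, $\Stab(\cN)$ is connected. If the graph is not Dynkin, $\Stab(\cN)$ is the universal cover of Ikeda's space $X_{\mathrm{reg}}/\W$, and it is contractible.
\end{theorem}
\begin{proof}
Suppose first that $\Q$ is Dynkin or affine. In the affine case, deform so that $Z$ does not vanish on the null root $\delta$. Stable classes are roots, so their phases can accumulate only at the phases of $\pm Z(\delta)$. After a rotation, an interval around $0$ contains no phase. By the support property, $\im Z$ is then bounded below by a positive constant on nonzero objects of $\cP(0,1]$. This heart has finite length, and Corollary \ref{C:hearts} places us in the principal component.

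For the other graphs, take $G$ as in Lemma \ref{L:regular} and rotate it to phase $1$. Let $Y$ be stable of phase $\phi$, with $H^jY\ne0$. Then $\Ext^1(G,H^jY)\ne0$ by (\ref{E:euler}). Lemma \ref{L:ext} and (\ref{E:CY}) give nonzero maps $G\to Y[1+j]$ and $Y[1+j]\to G[2]$. Neither is an isomorphism, since $H^jY\ne0$. Hence $0<\phi+j<2$.

It follows that $\cA=\cP(0,1]$ lies in $\D^{[0,1]}$, that $\cP(1)\subset\cH$, and that $\cH\subset\cP(0,2)$. Every $Y\in\cA$ thus fits into an exact sequence
$$0\to M\to Y\to N[-1]\to0,\qquad M=H^0Y,\quad N=H^1Y,$$
in $\cA$. As $\cH$ has finitely many simple objects, $\cH\subset\cP[\varepsilon,2-\varepsilon]$ for some $\varepsilon>0$. So there is a constant $C$, independent of $Y$, with
$$\re Z(M)\le C\im Z(Y),\qquad \re Z(N)\le C\im Z(Y).$$

Let $\rho$ be the sum of coordinates, and lift the path $Z_t=Z-t\rho$, $t\ge0$, as far as possible. The heart remains $\cA$. If $Y\in\cA$ is semistable for $Z_t$, comparing phases in the exact sequence shows that $-\re Z_t(M)$ and $-\re Z_t(N)$ are at most $|Z_t(Y)|$. Therefore
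$$t\big(\rho(M)+\rho(N)\big)\le2(C+1)\,|Z_t(Y)|.$$
This bounds the support constant away from $t=0$, so the path lifts for all $t$.

For large $t$ we have $\re Z_t<0$ on all nonzero modules. Then a semistable $Y\in\cA$ has $M=0$ if its phase is at most $1/2$, and $N=0$ otherwise. Hence $\cP_t(1/2,3/2]=\cH$, and we are in the principal component. This proves connectedness.

Now let $\Q$ be non-Dynkin. By \cite[Theorem 1.1 and \S1.1]{I}, the principal component covers $X_{\mathrm{reg}}/\W$. The fundamental group of this space is $\Z\times\B$, and it acts by even shifts and spherical twists. If $\beta[2k]$ acts trivially, then $\beta P_a\cong P_a[-2k]$ for all $a$.

Choose a nonzero semisimple $M\in\cH$ of antidominant class. On the enlarged graph,
$$(H^0(\beta^{-1}F),M)\le(\alpha_\infty,[M])<0.$$
Lemma \ref{L:ext} then gives $\Hom^1(F,\beta M)\ne0$. But $\Hom^j(F,M)=0$ for $j\ne1$, so $k=0$. By Corollary \ref{C:faithful}, $\beta=1$, and the covering is universal.

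Finally, $X_{\mathrm{reg}}/\W$ is homotopy equivalent to the product of a circle with the orbit space of the complexified hyperplane complement \cite[\S2]{I}, and so with the Salvetti complex of $\B$. The Salvetti complex of every Artin group of finite rank is aspherical \cite[Theorem 1.1]{O1}. Hence the universal cover is contractible.
\end{proof}

\begin{thebibliography}{BKT}
\bibitem[BDL]{BDL} Bapat A., Deopurkar A., Licata A., \emph{Spherical objects and stability conditions on 2-CY quiver categories}, Math. Z. \textbf{303} (2023).
\bibitem[BKT]{BKT} Baumann P., Kamnitzer J., Tingley P., \emph{Affine Mirkovi\'c--Vilonen polytopes}, Publ. Math. IHES \textbf{120} (2014).
\bibitem[Ba]{Ba} Bayer A., \emph{A short proof of the deformation property of Bridgeland stability conditions}, Math. Ann. \textbf{375} (2019).
\bibitem[BT]{BT} Brav C., Thomas H., \emph{Braid groups and Kleinian singularities}, Math. Ann. \textbf{351} (2011).
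\bibitem[Br]{Br} Bridgeland T., \emph{Stability conditions on triangulated categories}, Ann. of Math. \textbf{166} (2007).
\bibitem[BS]{BS} Brieskorn E., Saito K., \emph{Artin-Gruppen und Coxeter-Gruppen}, Invent. Math. \textbf{17} (1972).
\bibitem[CK]{CK} Crawley-Boevey W., Kimura Y., \emph{On deformed preprojective algebras}, arXiv:2108.00795.
\bibitem[FKS]{FKS} Frenkel I., Khovanov M., Schiffmann O., \emph{Homological realization of Nakajima varieties and Weyl group actions}, arXiv:math/0311485.
\bibitem[HW]{HW} Hara W., Wemyss M., \emph{Spherical objects in dimensions two and three}, arXiv:2205.11552.
\bibitem[I]{I} Ikeda A., \emph{Stability conditions for preprojective algebras and root systems of Kac-Moody Lie algebras}, arXiv:1402.1392.
\bibitem[IU]{IU} Ishii A., Uehara H., \emph{Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces}, J. Differential Geom. \textbf{71} (2005).
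\bibitem[IUU]{IUU} Ishii A., Ueda K., Uehara H., \emph{Stability conditions on $A_n$-singularities}, J. Differential Geom. \textbf{84} (2010).
\bibitem[K]{K} Kac V., \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.
\bibitem[K3]{K3} \emph{Connected components of spaces of stability conditions on twisted K3 surfaces}, arXiv:2612.44494.
\bibitem[KS]{KS} Khovanov M., Seidel P., \emph{Quivers, Floer cohomology, and braid group actions}, J. Amer. Math. Soc. \textbf{15} (2002).
\bibitem[O1]{O1} OpenAI, \emph{Harmonic heights and the Artin $K(\pi,1)$ conjecture}, preprint, September 2026, github.com/openai/math.
\bibitem[O2]{O2} OpenAI, \emph{Parabolic intersections in Artin groups}, preprint, September 2026, github.com/openai/math.
\end{thebibliography}
\end{document}
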